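\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BI}{\mathbb I}
\newcommand{\bJ}{\mathbf J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\Zip}{\mathrm{Zip}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\FEt}{\mathrm{FEt}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
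\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Arakelov equality and buildings]{The Arakelov equality in characteristic $p$\\ and uniformization by buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The small strata in the basic locus of a Shimura variety are glued according to a Bruhat--Tits building. We show that such a building is forced by a single numerical equality. For a smooth projective variety with a smooth map to the stack of linear or symplectic $F$-zips and with ample Hodge bundle, we prove an Arakelov inequality. When equality holds and the rank is at least two, we construct an affine building and a cocompact lattice $\Gamma$ acting on it, and prove that the \'etale fundamental group of the variety is the profinite completion of $\Gamma$. No connection, $p$-divisible group or lifting is assumed, and $p$ is arbitrary.
\end{abstract}

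\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Rapoport and Zink \cite{RZ} describe the basic locus of a Shimura variety as a quotient by discrete subgroups of a $p$-adic group $\bJ$. G\"ortz, He and Nie \cite{GHN} show that its dimension is at least the semisimple rank $r$ of $\bJ$, with equality exactly in the cases of Coxeter type. Their lower bound comes from the Ekedahl--Oort strata of dimension at most $r$. These strata are always basic, and they are unions of Deligne--Lusztig varieties indexed by simplices of the building of $\bJ$. In the cases of Coxeter type they fill the basic locus.

All descriptions of this kind start from a group over a local field and end with a configuration of varieties. In this paper we go in the opposite direction. We ask which properties of a variety in characteristic $p$ force a building and a lattice to exist.

Over the complex numbers, the answer to the corresponding question is numerical. Equality in the Miyaoka--Yau inequality gives a ball quotient \cite{Yau}, and equality in the Arakelov inequality characterizes certain Shimura varieties \cite{VZ}. The proofs use differential geometry. We prove a statement of the same form in characteristic $p$, with the variation of Hodge structure replaced by an $F$-zip \cite{MW} and the symmetric space replaced by an affine building.

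\subsection{}
Let $k$ be an algebraically closed field of characteristic $p>0$. Fix positive integers $c,d$ and put $h=c+d$. A \emph{zip} on a $k$-scheme consists of a vector bundle $H$ of rank $h$, subbundles $C$ and $D$ of ranks $d$ and $c$, and isomorphisms
\[
\varphi_0\colon (H/C)^{(p)}\to D,\qquad \varphi_1\colon C^{(p)}\to H/D .
\]
The standard example is $H^1_{\rm dR}$ of an abelian scheme, with its Hodge and conjugate filtrations. The \emph{Hodge line bundle} is $\omega=\det C$.

We treat two cases. In the linear case (L) there is no further structure. In the symplectic case (S) we have $c=d=g$, the bundle $H$ has a perfect alternating form for which $C$ and $D$ are Lagrangian, and $\langle\varphi_0(x^{(p)}),\varphi_1(y^{(p)})\rangle=\langle x,y\rangle^p$. We use the following constants.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
 & G & n & \kappa & m & r & \text{diagram}\\ \hline
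\text{(L)} & \mathrm{GL}_h & cd & h & \gcd(c,d) & m-1 & \tilde A_r\\
\text{(S)} & \mathrm{Sp}_{2g} & g(g+1)/2 & g+1 & g & \lfloor g/2\rfloor & \tilde C_r
\end{array}
\]
Put $f=h/m$ and $q=p^f$. The number $r$ is the semisimple rank of the group $\bJ$ attached to a basic $p$-divisible group of the given type, and the last column is its affine Coxeter diagram. Let $\Zip$ be the stack of zips of the given type.

\begin{definition}
A \emph{zip variety} is a connected smooth projective $k$-variety $X$ of dimension $n$, together with a zip such that the classifying morphism $\zeta\colon X\to\Zip$ is smooth and $\omega$ is ample.
\end{definition}

The fibers of $\zeta$ are the Ekedahl--Oort strata of $X$. We write $X_j$ for the union of the strata of dimension $j$, and $X_{\le j}$ for the union of those of dimension at most $j$.

\begin{theorem}[Section~\ref{sec:ineq}]\label{thm:A}
Let $X$ be a zip variety with $r\ge1$. Then
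\begin{equation}\label{eq:arakelov}
K_X\cdot\omega^{n-1}\ \ge\ \kappa\,\omega^n .
\end{equation}
Equality holds if and only if every component of the normalization of $X_{\le1}$ is a projective line with exactly $q+1$ points over $X_0$.
\end{theorem}

Our main result describes the case of equality.

\begin{theorem}[Theorems~\ref{thm:building} and~\ref{thm:pi1}]\label{thm:B}
Let $X$ be a zip variety with $r\ge2$ and $K_X\cdot\omega^{n-1}=\kappa\,\omega^n$. Then there are a thick, locally finite affine building $\sB$, of type $\tilde A_r$ in case {\rm(L)} and $\tilde C_r$ in case {\rm(S)}, and a group $\Gamma$ of type-preserving automorphisms acting freely and cocompactly on $\sB$, with the following properties.
\begin{enumerate}
\item The points of $X_0$ correspond to the $\Gamma$-orbits of vertices of type $0$. The components of $X_1$ correspond to the $\Gamma$-orbits of simplices whose type is the set of neighbors of $0$ in the diagram.
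\item The \'etale fundamental group $\pi_1(X)$ is isomorphic to the profinite completion $\widehat\Gamma$.
\end{enumerate}
\end{theorem}

Part (2) concerns the full fundamental group, including covers of degree divisible by $p$. By Tits's classification, a local field appears as soon as $r\ge3$, although the hypotheses mention none.

\begin{corollary}[Section~\ref{sec:arith}]\label{cor:C}
In Theorem~\ref{thm:B}, suppose that $r\ge3$. Then $\sB$ is the Bruhat--Tits building of a simple group $\bJ$ over a non-archimedean local field $F$. Either a subgroup of finite index in $\Gamma$ is an arithmetic lattice in $\bJ(F)$, or $F$ has positive characteristic and $\Gamma$ has infinite image in $\Aut(F)$. In both cases $\pi_1(X)$ is infinite, and all its open subgroups have finite abelianization.
\end{corollary}

In case (L) we also show that $X$ has Picard number one, so that $K_X\equiv h\omega$ (Proposition~\ref{prop:picard}).

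These results fall short of a classification. We do not prove that $X$ is an \'etale cover of a Shimura variety or of a moduli space of shtukas, and we do not exclude the second alternative in Corollary~\ref{cor:C}. Groups of that kind are called Galois lattices in \cite{BCL}, where their existence is left open.

\subsection{Comparison with previous results.}
The proposal to study proper varieties through smooth maps to stacks of zips is due to Goldring and Koskivirta \cite{GK,GK2}. Their strata Hasse invariants, obtained in the PEL case also by Boxer \cite{Bo}, are our main geometric input. The flag spaces below go back to Ekedahl and van der Geer \cite{EG}. The reduction of global questions to the smallest strata follows Oort \cite{Oo}.

On Siegel modular varieties, the curves in Theorem~\ref{thm:A} are of the kind found by Moret-Bailly \cite{MB}, and the supersingular strata were described by Harashita \cite{Ha} and Hoeve \cite{Ho}. Those descriptions, like that of \cite{GHN}, use lattices in an isocrystal. A zip does not provide an isocrystal, and we use intersection theory instead.

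Other approaches to uniformization in characteristic $p$ start from a flat bundle with bijective Kodaira--Spencer map; see Mochizuki \cite{Mo} for curves and Wakabayashi \cite{Wa} in higher dimension. If a zip has a connection whose Kodaira--Spencer map is generically bijective, then \eqref{eq:arakelov} follows by taking a determinant. Theorem~\ref{thm:A} needs no connection.

\subsection{Outline of the paper.}
Section~\ref{sec:zips} introduces smooth varieties $Y_R$, finite over $X$, which play the role of Grassmannians in the basic locus. In Section~\ref{sec:degrees} we count their points over $X_0$ and prove Theorem~\ref{thm:A}. In Section~\ref{sec:building} we compare this count with a bound from the Hodge index theorem and obtain the building. Section~\ref{sec:consequences} treats the fundamental group and the Picard number. Section~\ref{sec:examples} contains examples.

\section{Zips and flags}\label{sec:zips}

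\subsection{Setup}
Until Section~\ref{sec:examples}, $X$ is a zip variety with $r\ge1$. Points are $k$-points, and Chow groups have rational coefficients. We write $\FEt(W)$ for the category of finite \'etale covers of $W$. We use two facts about zips.

\begin{itemize}
\item[(Z1)] The stack $\Zip$ is smooth of dimension $0$. Its points $w$ correspond to the Schubert cells in the Grassmannian of $d$-planes in $k^h$, or in the Lagrangian Grassmannian in case (S). If the cell has dimension $j$, then $w$ has codimension $n-j$, and we call $j$ the length of $w$ \cite{MW,PWZ}.
\item[(Z2)] On the reduced closure of each point $w$, some positive power of $\omega$ has a section whose non-vanishing locus is $w$ \cite[Th.~I.1.1]{GK}. This holds for all $p$, because the character defining $\omega$ is quasi-constant; see \cite[\S I.2]{GK}.
\end{itemize}

By (Z1) there is one point of length $0$ and one of length $1$. There are two points of length $2$ in case (L), and one in case (S). Since $\zeta$ is smooth, the stratum $X_w=\zeta^{-1}(w)$ is smooth, of pure dimension equal to the length of $w$. Taking the divisors of the sections in (Z2) repeatedly, we find that
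\begin{equation}\label{eq:classes}
\omega^{n-j}\ \text{is a linear combination of the classes }[\overline{X_w}]\text{ with $w$ of length $j$.}
\end{equation}

\begin{lemma}\label{lem:lefschetz}
Let $W\to X$ be a finite morphism which is \'etale over each $X_j$. Let $W_j$ and $W_{\le j}$ be the inverse images of $X_j$ and $X_{\le j}$.
\begin{enumerate}
\item Each $W_j$ is affine, and every non-empty connected component of $W$ meets $W_0$.
\item The map $\pi_0(W_{\le1})\to\pi_0(W)$ is bijective.
\item Restriction $\FEt(W)\to\FEt(W_{\le2})$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ have length $j$. On the reduced scheme $X_{\le j}$, the ideal of the complement of $X_w$ maps isomorphically to an ideal on $\overline{X_w}$ whose zero set is the boundary. A power of the section in (Z2) lies in this ideal, so it extends by zero to $X_{\le j}$. Adding suitable powers of these sections, we see that $W_{\le j-1}$ is the zero set of a section of an ample line bundle on $W_{\le j}$. Thus $W_j$ is affine. It is smooth of pure dimension $j$, so for $j>0$ none of its components is closed in $W$. This gives (1).

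For $j\ge2$, the closure of a component of $W_j$ meets $W_{\le j-1}$ in the support of an ample divisor, which is connected and non-empty. Two such closures can meet only inside $W_{\le j-1}$. This gives (2).

For (3) we use Grothendieck's Lefschetz theorem in the following form \cite[Section 0ELB]{Stacks}. If $V$ is proper over $k$, if $V'$ is the zero scheme of a section of an ample line bundle, and if $V-V'$ is smooth of pure dimension at least $3$, then $\FEt(V)\to\FEt(V')$ is an equivalence. Apply this to $W_{\le j}$ for $j=n,\dots,3$.
\end{proof}

\subsection{Flag spaces}
Let $\BI=\BZ/m$ in case (L), and $\BI=(\BZ/g)/\{\pm1\}=\{0,\dots,r\}$ in case (S). This is the vertex set of the diagram $\tilde A_r$, respectively $\tilde C_r$. In case (S) we identify subsets of $\BI$ with symmetric subsets of $\BZ/g$.

The letter $R$ always denotes a subset of $\BI$ containing $0$. An \emph{$R$-flag} is a flag $(C_j)$ with one step of rank $j$ for every $j\in[0,h]$ whose class modulo $m$ lies in $R$. In case (S) we require $C_{h-j}=C_j^\perp$. Let $\Fl_R=G/P_R$ be the variety of $R$-flags in $k^h$. Let $\cF_R\to X$ be the bundle of $R$-flags in $H$ with $C_d=C$. It is smooth and projective, of the same dimension as $\Fl_R$.

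For a subbundle $V\supset C$ put $\Phi(V)=\varphi_0((V/C)^{(p)})$. For $V\subset C$ let $\Phi(V)$ be the inverse image in $H$ of $\varphi_1(V^{(p)})$. These rules are consistent if we identify the two trivial steps $0$ and $H$ and read indices modulo $h$, which we do. On $\cF_R$ we get a second $R$-flag $D_\bullet$, defined by
\[
D_{j-d}=\Phi(C_j).
\]

\begin{lemma}\label{lem:smooth}
The morphism $(C_\bullet,D_\bullet)\colon\cF_R\to[G\backslash(\Fl_R\times\Fl_R)]=[P_R\backslash G/P_R]$ is smooth.
\end{lemma}

\begin{proof}
This is the argument of \cite{GK} for full flags. Given a zip with an $R$-flag through $C$, choose locally a basis $(e_j)$ adapted to $C_\bullet$. Choose a second basis $(e'_j)$ with $e'_j=\varphi_0(e_{d+j}^{(p)})$ for $j\le c$ and $e'_{c+j}\equiv\varphi_1(e_j^{(p)})$ modulo $D$. In case (S), insert a minus sign in the last condition and take both bases symplectic. The second basis is adapted to $D_\bullet$.

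The choices form a torsor under a smooth connected group $E_R\subset P_R\times P_R$, and the transition matrix is an arbitrary element of $G$. So the stack of zips with such a flag is $[E_R\backslash G]$. It is smooth over $[P_R\backslash G/P_R]$, and $\cF_R\to[E_R\backslash G]$ is a base change of $\zeta$.
\end{proof}

A Schubert condition on $C_\bullet$ relative to $D_\bullet$ therefore defines a subscheme of $\cF_R$ of the same dimension as the Schubert variety, which is smooth if the Schubert variety is. It is pulled back from an irreducible substack of $[E_R\backslash G]$, of dimension smaller by $n$. We call that substack its \emph{universal version}.

The element $d$ of $\BZ/h$ has order $f$ and generates the multiples of $m$. Put $\Psi=\Phi^f$, wherever this is defined. The following two rules are immediate from the definitions.

\begin{itemize}
\item[(F1)] Suppose that $C_{i-ad}=D_{i-ad}$ for $0<a<f$. Then $C_{i-ad}=\Phi^a(C_i)$ for these $a$, and $D_i=\Psi(C_i)$.
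\item[(F2)] Suppose that this holds for two indices $i<i'$ with no multiple of $m$ strictly between them. Then $D_{i'}/D_i\cong(C_{i'}/C_i)^{(q)}$.
\end{itemize}

\subsection{The varieties $Y_R$}
Let $Y_R^0\subset\cF_R$ be the locus where $C_\bullet=D_\bullet$. It is a finite reduced scheme. For $R\ne\{0\}$, let
\[
Y_R=\{\,C_j=D_j\text{ for all }j\ne d\,\}\subset\cF_R .
\]
Let $d-u$ and $d+v$ be the indices next to $d$ in an $R$-flag. Let $\Gr_R$ be the Grassmannian of $u$-planes in $k^{u+v}$ in case (L), and the Lagrangian Grassmannian of $k^{2u}$ in case (S), where $u=v$. Then $Y_R$ is smooth and projective of pure dimension $\dim\Gr_R$.

For $R_1=\{0,\pm1\}$ we write $Y=Y_{R_1}$ and $Y^0=Y^0_{R_1}$. This $Y$ is a curve. We call its connected components \emph{lines}.

\begin{lemma}\label{lem:Y}
\begin{enumerate}
\item The morphism $Y_R\to X$ is finite and unramified. It is \'etale over each $X_j$.
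\item The map $Y^0_{\{0\}}\to X$ is a bijection onto $X_0$. The inverse image of $X_0$ in $Y_R$ is $Y_R^0$.
\item The curve $Y$ is the normalization of $X_{\le1}$, and $Y-Y^0\cong X_1$.
\item Every point of $Y_R^0$ lifts to $Y^0_\BI$. Every point of $Y_R$ over $X_1$ lifts to $Y_\BI$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A first order deformation of $C_\bullet$ in a fixed zip does not change $D_\bullet$, since $D_\bullet$ is built from Frobenius pullbacks. So the proper morphism $Y_R\to X$ is unramified, and hence finite. Its universal version is flat over each reduced stratum of $\Zip$, by generic flatness and homogeneity.

(2) The universal version of $Y^0_{\{0\}}$ has dimension $-n$, so its image is the point of length $0$. By (F1), a flag in $Y^0_{\{0\}}$ consists of the iterates $\Phi^a(C)$, so it is determined by the zip. Moreover $\Psi(C)=C$ on $X_0$. On $Y_R$ we have $D_d=\Psi(C)$, which gives the second assertion.

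(3) On $Y-Y^0$ we have
\begin{equation}\label{eq:recover}
C_{d-1}=C\cap\Psi(C),\qquad C_{d+1}=C+\Psi(C).
\end{equation}
By (F1), the flag is again determined by the zip. The universal version of $Y$ is irreducible of dimension $1-n$ and finite over $\Zip$. Its image is therefore the closure of the point of length $1$. Now use (1) and (2).

(4) Take a point of $Y_R$ over $x\in X_1$. Its step of rank $d-u$ lies in $C\cap\Psi(C)$, and its step of rank $d+v$ contains $C+\Psi(C)$. By \eqref{eq:recover} and (F1), we can merge it with the point of $Y$ over $x$ to get a point of $Y_{R\cup R_1}$.

So consider a point of $Y_R^0$, or a point of $Y_R$ with $R\supset R_1$. The complete refinements of its part $C_0\subset\dots\subset C_m$ form a product of flag varieties. By (F2), this product carries a Frobenius endomorphism, given by $V\mapsto\Psi(V)$ in case (L) and by $V\mapsto\Phi(V)^\perp$ in case (S). The required lifts correspond to its fixed points. These exist by Lang's theorem.
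\end{proof}

Put $\sC=Y^0_\BI$. The last paragraph also shows the following.

\begin{itemize}
\item[(F3)] Each fiber of $\sC\to X_0$ is the set of chambers of the spherical building of $\mathrm{GL}_m(\BF_q)$ in case (L), and of the unitary group $\mathrm U_g(\BF_p)$ in case (S). Its set of types is $\BI-\{0\}$. Its residues of type $\BI-R$ are fibers of $\sC\to Y_R^0$.
\end{itemize}

\section{Some degree formulas}\label{sec:degrees}

\subsection{Counting points over $X_0$}
On $Y_R$ consider the bundles
\[
\cV=C_{d+v}/C_{d-u},\qquad \cS=C/C_{d-u},\qquad \cQ=\cV/\cS .
\]
We do not have a map $Y_R\to\Gr_R$, but the Chern classes behave as if there were one.

\begin{proposition}\label{prop:count}
Let $W$ be a connected component of $Y_R$. There is a positive integer $\lambda(W)$ such that
\[
\sharp(W\cap Y_R^0)=\lambda(W)\cdot\sharp\Gr_R(\BF_q).
\]
If $R\supset R_1$, then $\lambda(W)=\deg_W\cQ=-\deg_W\cS$.
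\end{proposition}

\begin{proof}
Put $\cS'=D_d/C_{d-u}$ and $\cQ'=\cV/\cS'$. By (F2), $\cS'\cong\cS^{(q)}$ and $\cQ'\cong\cQ^{(q)}$. Computing the Chern classes of $\cV$ from its two filtrations gives $c_i(\cV)=q^ic_i(\cV)$. Hence $c(\cS)c(\cQ)=1$. In case (S) we also have $\cQ=\cS^\vee$. These are the defining relations of the rational Chow ring of $\Gr_R$. So there is a graded ring homomorphism
\[
\theta\colon \mathrm{CH}^*(\Gr_R)\to\mathrm{CH}^*(W)
\]
which sends the Chern classes of the tautological bundles to those of $\cS$ and $\cQ$. The class of a point is sent to $c_v(\cQ)^u$ in case (L), and to $c_1(\cQ)c_2(\cQ)\cdots c_u(\cQ)$ in case (S). Its degree $\lambda(W)$ is therefore an integer.

The scheme $W\cap Y_R^0$ is the locus $\cS=\cS'$. It is reduced and of the expected dimension. Its class is the pullback of the equivariant class of the diagonal of $\Gr_R\times\Gr_R$, which is a universal polynomial in the Chern classes of $\cS,\cQ,\cS',\cQ'$. Substitute $c_i(\cS')=q^ic_i(\cS)$ and $c_i(\cQ')=q^ic_i(\cQ)$. On $\Gr_R$ itself, the resulting polynomial is the class of the fixed locus of the $q$-Frobenius. Thus
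\[
[W\cap Y_R^0]=\sharp\Gr_R(\BF_q)\cdot\theta([\mathrm{pt}]).
\]
Finally, $\lambda(W)>0$ because $W$ meets $Y_R^0$ by Lemma~\ref{lem:lefschetz}(1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{sec:ineq}
Write $\cF=\cF_{R_1}$. Let $\Fl'$ be the variety of $R_1$-flags with the step of rank $d$ omitted. Through $C_\bullet$, its tangent bundle defines a bundle $T'$ on $\cF$. By Lemma~\ref{lem:smooth}, the normal bundle of $Y$ in $\cF$ is $T'|_Y$.

In the same way, the tangent bundle of the Grassmannian in (Z1) defines a bundle $T''$ on $X$. It is $\Hom(C,H/C)$ in case (L), and the bundle of symmetric maps $C\to C^\vee$ in case (S). The zip structure gives $c_1(H)=p\,c_1(H)$, so $c_1(H)=0$. Hence $c_1(T'')=-\kappa\omega$ in both cases.

The two projections of $\Fl_{R_1}$ give two filtrations of its tangent bundle, and so
\[
c_1(T_{\cF/X})+c_1(T'')=c_1(\cS^\vee\otimes\cQ)+c_1(T').
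\]
By adjunction,
\[
K_Y=K_X-c_1(T_{\cF/X})+c_1(T')=K_X-\kappa\omega-c_1(\cS^\vee\otimes\cQ).
\]
On a line $\ell$ of genus $p_a(\ell)$, the class $K_X-\kappa\omega$ therefore has degree $2p_a(\ell)-2+2\lambda(\ell)$.

By \eqref{eq:classes} we have $\omega^{n-1}=\gamma[X_{\le1}]$ for some rational number $\gamma$. It is positive because $\omega$ is ample. By Lemma~\ref{lem:Y}(3),
\[
(K_X-\kappa\omega)\cdot\omega^{n-1}=2\gamma\sum_\ell\bigl(p_a(\ell)+\lambda(\ell)-1\bigr).
\]
Each term is non-negative by Proposition~\ref{prop:count}. It vanishes exactly when $\ell\cong\BP^1$ and $\lambda(\ell)=1$. The last condition says that $\ell$ has $q+1$ points over $X_0$. \qed

\section{The building}\label{sec:building}

In this section and the next, we assume that $r\ge2$ and that equality holds in \eqref{eq:arakelov}. Thus $m\ge3$ in case (L) and $g\ge4$ in case (S).

\subsection{Strategy}
We make $\sC$ into a chamber system and apply the following theorem of Tits. For the language of chamber systems we refer to \cite{Ro}.

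\begin{theorem}[{\cite{T1}, \cite[Theorem 4.9]{Ro}}]\label{thm:tits}
Consider a connected chamber system whose residues of rank two are generalized polygons, as prescribed by a Coxeter diagram. If all its residues of rank three and spherical type are buildings, then its universal $2$-cover is a building with that diagram.
\end{theorem}

In Step (I), Proposition~\ref{prop:count} gives a lower bound for the size of every proper residue. In Step (II), the Hodge index theorem gives a matching upper bound in rank two. In Step (III), counting galleries gives the upper bound in higher rank.

\subsection{Step (I): The chamber system}
For $R\supset R_1$, the morphism $Y_R\to Y$ is a finite unramified map of smooth curves. Since the lines are simply connected, it is an isomorphism on each component. In particular, each component of $Y_\BI$ contains $q+1$ points of $\sC$. We call these subsets of $\sC$ the \emph{panels of type $0$}. The panels of the other types are given by (F3).

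A panel of type $i$ has $q_i+1$ elements. Here $q_i=q$, except that in case (S) we have $q_r=p$ for even $g$ and $q_r=p^3$ for odd $g$.

\begin{lemma}\label{lem:residues}
The chamber system $\sC$ is connected. For $R\ne\{0\}$, its residues of type $\{0\}\cup(\BI-R)$ are the fibers of the surjection $\sC\to\pi_0(Y_R)$.
\end{lemma}

\begin{proof}
Let $W=Y_R$ if $R\neq\{0\}$, and $W=X$ if $R=\{0\}$. The map $\sC\to\pi_0(W)$ is constant on residues of the stated type. It is surjective by Lemmas~\ref{lem:lefschetz}(1) and~\ref{lem:Y}(4).

By Lemma~\ref{lem:Y}, the curve $W_{\le1}$ is the union of the images of the components of $Y_\BI$. The points over $X_0$ on such an image are the images of the chambers in one panel of type $0$. If two of these curves meet, they have a common point in $W_0$, because $W_1$ is smooth. The fibers of $\sC\to W_0$ are residues of type $\BI-R$ by (F3). So the chambers over a connected component of $W_{\le1}$ form a single residue of type $\{0\}\cup(\BI-R)$. Now apply Lemma~\ref{lem:lefschetz}(2).
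\end{proof}

For $J\subsetneq\BI$ let $\nu_J=\sum_w q_w$. The sum runs over the finite Coxeter group of type $J$, and $q_w=q_{i_1}\cdots q_{i_l}$ for a reduced word $i_1\cdots i_l$ of $w$. This is the number of chambers in a building of type $J$ with parameters $q_i$.

\begin{corollary}\label{cor:lower}
A residue of $\sC$ of type $J\subsetneq\BI$ has at least $\nu_J$ chambers.
\end{corollary}

\begin{proof}
If $0\notin J$, this is (F3). Otherwise put $R=\{0\}\cup(\BI-J)$. The connected component of $0$ in the diagram $J$ is $\{-u+1,\dots,v-1\}$ in case (L), and $\{0,\dots,u-1\}$ in case (S). All its parameters are equal to $q$. By the Bruhat decomposition of $\Gr_R$,
\[
\nu_J=\sharp\Gr_R(\BF_q)\cdot\nu_{J-\{0\}}.
\]
Each fiber of $\sC\to Y_R^0$ has $\nu_{J-\{0\}}$ elements. The claim follows from Lemma~\ref{lem:residues} and Proposition~\ref{prop:count}.
\end{proof}

\subsection{Step (II): Residues of rank two}
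Residues whose type does not contain $0$ are covered by (F3). Suppose that $i\ne0$ is not a neighbor of $0$, and let $R=\BI-\{i\}$. Then $Y_\BI\to Y_R$ is a trivial covering over each component of $Y_R$. By Lemma~\ref{lem:residues}, a residue of type $\{0,i\}$ is the product of two panels, that is, a generalized digon.

For the type $\{0,1\}$ we use surfaces. Put
\[
\begin{array}{llll}
R_2=\{-1,0,1,2\},&\epsilon=1,&t=q^2+q+1&\text{in case (L)},\\[2pt]
R_2=\{0,\pm1,\pm2\},&\epsilon=2,&t=(q+1)(q^2+1)&\text{in case (S)}.
\end{array}
\]
For $R\supset R_2$, let $Z_R\subset\cF_R$ be defined by the condition $D_d\subset C_{d+1}$ together with $C_j=D_j$ for all $j\notin\{d,d+1\}$ in case (L), and for all $j\notin\{d-1,d,d+1\}$ in case (S).

The corresponding Schubert variety is a ruled surface: one first chooses $C_{d+1}$ between $D_d$ and $D_{d+2}$, and then $C_d$ between $C_{d-1}$ and $C_{d+1}$. So $Z_R$ is a smooth projective surface. A fiber and a section of the ruling define smooth curves
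\[
A=\{C_{d+1}=D_{d+1}\}=Y_R,\qquad B=\{C_d=D_d\}
\]
on $Z_R$, which meet transversally in $Y_R^0$. We call $A\cup B$ the \emph{boundary} of $Z_R$.

\begin{lemma}\label{lem:surface}
\begin{enumerate}
\item Every component of $A$ or $B$ is a projective line containing $q+1$ points of $Y_R^0$. The components of $A$ have self-intersection $-q$, and those of $B$ have self-intersection $-\epsilon$.
\item Every connected component of $A\cup B$ contains at least $t$ components of $B$.
\item The morphism $Z_R\to Z_{R_2}$ is finite \'etale.
\item The boundary is the inverse image of $X_{\le1}$. For $R=R_2$, its complement maps bijectively onto a stratum $X_{w^+}$ of dimension $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We already know the components of $A$. Its normal bundle is
\[
\Hom(D_{d+1}/D_d,\ D_{d+2}/D_{d+1}).
\]
By (F2), the first line bundle is $\cQ^{(q)}$, of degree $q$ on each component. The second is isomorphic to its own $q$-th power, so it has degree $0$.

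Let $R'=R-\{1\}\subset\BI$. By (F1), a point of $B$ is a point of $Y^0_{R'}$ together with an arbitrary line $C_{d+1}/C$ in $C_{d+2}/C$. So $B$ is a $\BP^1$-bundle over $Y^0_{R'}$. The points of $A$ on a fiber are the $q+1$ lines fixed by $\Psi$. The normal bundle of $B$ is $\Hom(C/C_{d-1},C_{d+1}/C)$. On a fiber, $C_{d+1}/C$ has degree $-1$. The bundle $C/C_{d-1}$ is trivial in case (L) and dual to $C_{d+1}/C$ in case (S).

(2) Put $J=\BI-R$. By Lemma~\ref{lem:residues} and (F3), the components of $A$, the components of $B$ and the points of $A\cap B$ correspond to the residues of types $J\cup\{0\}$, $J\cup\{1\}$ and $J$. So the connected components of $A\cup B$ correspond to the residues of type $J\cup\{0,1\}$, that is, to the components of $Y_{R'}$. Apply Proposition~\ref{prop:count}, noting that $\sharp\Gr_{R'}(\BF_q)=t$.

(3) The additional steps satisfy $C_j=D_j$. So the map is unramified, as in Lemma~\ref{lem:Y}(1). It is a proper map between smooth surfaces, hence finite \'etale.

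(4) The curve $A$ maps to $X_{\le1}$ and $B$ maps to $X_0$. Off the boundary, $\Psi(C)\ne C$, and $C_{d+1}=C+\Psi(C)$ is not fixed by $\Psi$. By Lemma~\ref{lem:Y}, such a point does not lie over $X_{\le1}$. There we have \eqref{eq:recover} and $C_{d+2}=C_{d+1}+\Psi(C_{d+1})$. For $R=R_2$ these formulas and (F1) recover the flag from the zip. The universal version of $Z_{R_2}$ is irreducible of dimension $2-n$, so its image is the closure of a point $w^+$ of length $2$.
\end{proof}

The next proposition is the central step. The trace computation in its proof is of the kind used by Feit and Higman \cite{FH}; the bound on the eigenvalues comes from geometry.

\begin{proposition}\label{prop:polygon}
Every connected component of $Z_R$ is simply connected and has connected boundary. The dual graph of this boundary is a generalized triangle in case {\rm(L)} and a generalized quadrangle in case {\rm(S)}.
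\end{proposition}

\begin{proof}
Let $S$ be a connected finite \'etale cover, of degree $e\ge1$, of a component of $Z_R$. The inverse image of the boundary in $S$ is non-empty, since otherwise $S$ would be finite over the affine scheme $X_2$. It consists of projective lines $A_1,\dots,A_s$ and $B_1,\dots,B_s$, with the numerical properties of Lemma~\ref{lem:surface}(1). Lemma~\ref{lem:surface}(2) gives
\begin{equation}\label{eq:lower}
s\ge et .
\end{equation}

Let $N=(A_i\cdot B_j)$ and $M=NN^{\mathsf T}$. For $\alpha\in\mathbb R^s$, the divisor
\[
\Delta_\alpha=\sum_i\alpha_iA_i+\epsilon^{-1}\sum_j(N^{\mathsf T}\alpha)_jB_j
\]
satisfies
\[
\Delta_\alpha^2=\epsilon^{-1}\alpha^{\mathsf T}(M-\epsilon qI)\alpha .
\]
By the Hodge index theorem, $M-\epsilon qI$ has at most one positive eigenvalue. The constant vector is an eigenvector of $M$ with eigenvalue $(q+1)^2>\epsilon q$. Hence all other eigenvalues of $M$ lie in $[0,\epsilon q]$.

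The dual graph of the boundary is bipartite and $(q+1)$-regular, possibly with multiple edges. For $a=1,2$, let $M_a$ be the matrix counting paths of length $2a$ without backtracking between the vertices $A_i$. Then
\[
M=(q+1)I+M_1,\qquad M_1^2=q(q+1)I+(q-1)M_1+M_2 .
\]
Define
\[
T=\begin{cases}
M-qI=I+M_1&\text{in case (L)},\\[4pt]
\dfrac{M(M-2qI)}{q+1}=I+M_1+\dfrac{M_2}{q+1}&\text{in case (S)}.
\end{cases}
\]
The eigenvalue of $T$ on the constant vector is $t$, and its other eigenvalues are at most $0$. Its diagonal entries are at least $1$. Therefore
\[
s\le\tr T\le t .
\]
Comparing with \eqref{eq:lower}, we get $e=1$ and $s=t$. Thus the component is simply connected. Its boundary is connected by Lemma~\ref{lem:surface}(2).

Moreover, all other eigenvalues of $T$ vanish, so every entry of $T$ equals $1$. In case (L), this excludes cycles of length $2$ or $4$ in the dual graph. In case (S), the matrices $M_1$ and $M_2$ have zero diagonal, and $M_2$ vanishes wherever $M_1$ does not. This excludes cycles of length $2$, $4$ or $6$. A $(q+1)$-regular bipartite graph with $t$ vertices on each side and with this girth attains the Moore bound. It is a generalized triangle, respectively quadrangle.
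\end{proof}

Taking $R=\BI$ settles the residues of type $\{0,1\}$.

In case (L) the type $\{0,-1\}$ remains. The dual zip $(H^\vee,C^\perp,D^\perp)$ again makes $X$ a zip variety, with numerically the same Hodge bundle. Taking annihilators commutes with $\Phi$ and exchanges the types $i$ and $-i$. So the results above apply to the type $\{0,-1\}$, with surfaces $Z_R^-$ and a stratum $X_{w^-}$. On $X_{w^+}$, the space $C\cap\Psi(C)$ is fixed by $\Psi$ and $C+\Psi(C)$ is not. On $X_{w^-}$ it is the other way round. Hence $w^+\ne w^-$, and by (Z1)
\begin{equation}\label{eq:X2}
X_2=X_{w^+}\sqcup X_{w^-}\ \text{ in case (L)},\qquad X_2=X_{w^+}\ \text{ in case (S)}.
\end{equation}

\subsection{Step (III): Residues of higher rank}
We now know that $\sC$ is a chamber system of type $\tilde A_r$, respectively $\tilde C_r$.

\begin{lemma}\label{lem:proper}
Every residue of $\sC$ of type $J\subsetneq\BI$ is a building.
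\end{lemma}

\begin{proof}
Fix a reduced word for each element of the Coxeter group of type $J$. Let $x$ be a chamber of the residue. There are $\nu_J$ galleries starting at $x$ whose type is one of these words.

Since the residues of rank two are generalized polygons, a braid move on the type of a gallery can be realized without changing its ends. By Tits's solution of the word problem, a minimal gallery has reduced type, and it can be changed into a gallery of one of the fixed types. So our $\nu_J$ galleries reach every chamber of the residue. By Corollary~\ref{cor:lower}, they reach each chamber exactly once.

Thus for each pair $x,y$ there is a unique element $\delta(x,y)$ of the Coxeter group such that a reduced word is the type of a gallery from $x$ to $y$ if and only if it represents $\delta(x,y)$. This is the definition of a building \cite[Chapter 3]{Ro}.
\end{proof}

\begin{theorem}\label{thm:building}
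We have $\sC=\Gamma\backslash\sB$, where $\sB$ is a thick, locally finite building of type $\tilde A_r$, respectively $\tilde C_r$, and $\Gamma$ preserves types and acts freely on the simplices of $\sB$. Assertion {\rm(1)} of Theorem~\ref{thm:B} holds.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:proper} and Theorem~\ref{thm:tits}, the universal $2$-cover $\sB$ of $\sC$ is a building. Let $\Gamma$ be the group of deck transformations. A residue of type $J\subsetneq\BI$ in $\sB$ maps onto one in $\sC$. Both have $\nu_J$ chambers, so the map is bijective. Hence $\Gamma$ acts freely on simplices.

By (F3), the points of $X_0$ are the residues of type $\BI-\{0\}$. By Lemma~\ref{lem:residues}, the lines are the residues of type $\BI-\{\pm1\}$. This is assertion (1).
\end{proof}

\section{Consequences for the variety}\label{sec:consequences}

\subsection{The fundamental group}
We use the following form of descent. Let $\pi\colon W'\to W$ be a proper surjective morphism of $k$-schemes of finite type. Let $V\subset W$ be closed, put $V'=\pi^{-1}(V)$, and suppose that $\pi$ is injective on points outside $V'$. Then
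\begin{equation}\label{eq:descent}
\FEt(W)\simeq\FEt(W')\times_{\FEt(V')}\FEt(V).
\end{equation}
Indeed, finite \'etale covers descend along $W'\sqcup V\to W$ and are insensitive to nilpotents \cite[IX, 4.10 and 4.12]{SGA1}. The scheme $W'\times_WW'$ is the union of the diagonal and $V'\times_VV'$, so a descent datum is the same as an object on the right side of \eqref{eq:descent}.

\begin{theorem}\label{thm:pi1}
The category $\FEt(X)$ is equivalent to the category of finite $\Gamma$-sets. Hence $\pi_1(X)\cong\widehat\Gamma$.
\end{theorem}

\begin{proof}
By a \emph{local system} on $\sC$ we mean a finite set for each chamber, together with a transitive system of bijections within each panel. It is \emph{trivial} on a residue if transport along every closed gallery in that residue is the identity. Finite $\Gamma$-sets are equivalent to finite $2$-covers of $\sC$, that is, to local systems which are trivial on all residues of rank two. Such a local system is trivial on every proper residue, since these lift isomorphically to $\sB$.

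Put $J_0=\BI-\{0\}$ and $J_1=\BI-\{\pm1\}$, so that $J_0\cup J_1=\BI$. Apply \eqref{eq:descent} to $Y\to X_{\le1}$ and $V=X_0$. Since the lines are simply connected, a cover of $X_{\le1}$ consists of a finite set for each point of $X_0$, a finite set for each line, and a bijection between the two relevant sets for each point of $Y^0$. These three index sets are the sets of residues of types $J_0$, $J_1$ and $J_0\cap J_1$. Therefore $\FEt(X_{\le1})$ is the category of local systems which are trivial on the residues of types $J_0$ and $J_1$.

Let $Z=Z_{R_2}\sqcup Z^-_{R_2}$ in case (L), and $Z=Z_{R_2}$ in case (S). By Lemma~\ref{lem:surface}(4) and \eqref{eq:X2}, we may apply \eqref{eq:descent} to $Z\to X_{\le2}$ and $V=X_{\le1}$. Each component of $Z$ is simply connected and has connected boundary. So $\FEt(X_{\le2})$ is the full subcategory of $\FEt(X_{\le1})$ consisting of the covers which become trivial on the boundary of each component of $Z$.

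By Lemma~\ref{lem:surface}(3) and Proposition~\ref{prop:polygon}, the map $Z_\BI\to Z_{R_2}$ is an isomorphism on each component. It is surjective by Lemma~\ref{lem:Y}(4). The boundary of a component of $Z_\BI$ is a configuration of projective lines whose dual graph is a residue of type $\{0,1\}$, and the pullback of a cover is given by the restriction of its local system to this residue. The same holds for $Z^-_\BI$ and the type $\{0,-1\}$. So the additional condition is triviality on the residues of types $\{0,1\}$ and $\{0,-1\}$.

Every other pair of types is contained in $J_0$ or $J_1$. Hence $\FEt(X_{\le2})$ is the category of finite $\Gamma$-sets. Lemma~\ref{lem:lefschetz}(3) finishes the proof.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:C}}\label{sec:arith}
We use the following results, which are collected in \cite[\S1.1]{BCL}. A thick, locally finite, irreducible affine building of dimension $r\ge3$ is the Bruhat--Tits building of an adjoint simple group $\bJ$ of rank $r$ over a non-archimedean local field $F$ \cite{T2}, \cite[Chapter 28]{We}. There is a homomorphism $\Aut(\sB)\to\Aut(F)$ whose kernel contains $\bJ(F)$ with finite index. The group $\Aut(F)$ is profinite, and it is finite if $F$ has characteristic $0$. Every lattice in $\bJ(F)$ is arithmetic \cite{Ma,Ve}. This gives the two alternatives.

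In the first case, $\Gamma$ is an infinite, finitely generated linear group, so it is residually finite. In the second case it has infinite image in a profinite group. Either way $\widehat\Gamma$ is infinite.

The group $\bJ(F)$ has Kazhdan's property (T), and it is normal and cocompact in $\Aut(\sB)$. So $\Aut(\sB)$ and its lattice $\Gamma$ have property (T). All subgroups of finite index in $\Gamma$ therefore have finite abelianization. Now apply Theorem~\ref{thm:pi1}. \qed

\subsection{The Picard number}

\begin{proposition}\label{prop:picard}
In case {\rm(L)}, the variety $X$ has Picard number one. In particular, $K_X$ is numerically equivalent to $h\omega$.
\end{proposition}

\begin{proof}
In a component of $Z_\BI$, contract the $(-1)$-curves $B_j$, and call the resulting surface $P$. The map to $X$ factors through $P$. By Proposition~\ref{prop:polygon}, the images of the $A_i$ are smooth rational curves, with all intersection numbers and self-intersection numbers equal to $1$. By the Hodge index theorem they are numerically equivalent. The surface $P$ is rational, and the linear system of one of these curves is a birational morphism $P\to\BP^2$. A contracted curve would miss all the $A_i$, so it would be finite over the affine scheme $X_2$. This is impossible, and $P\cong\BP^2$. The same holds for $Z^-_\BI$.

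Let $L$ be a rational divisor class on $X$. Attach to each chamber the degree of $L$ on the component of $Y_\BI$ through it. This function is constant on the residues of types $\{0,1\}$ and $\{0,-1\}$, because $P\cong\BP^2$. It is constant on the residues of type $\BI-\{\pm1\}$ by Lemma~\ref{lem:residues}. So it is constant.

After subtracting a multiple of $\omega$, we may assume that it is zero. Then $L$ is numerically trivial on all the planes $P$, which cover $X_{\le2}$. By \eqref{eq:classes},
\[
L\cdot\omega^{n-1}=L^2\cdot\omega^{n-2}=0 .
\]
Since $\omega$ is ample, $L$ is numerically trivial \cite[Theorem 9.6.3]{Kl}.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Take a compact unitary Shimura variety of PEL type, with signature $(c,d)$ at one real place and definite at the others. Suppose that the level is neat and hyperspecial at $p$, and that the datum splits completely at $p$. A direct factor of $H^1_{\rm dR}$ is a zip of type (L). Its classifying map is smooth \cite{Zh}, its Hodge bundle is ample, and the Kodaira--Spencer isomorphism gives $K\equiv h\omega$. So the connected components of the geometric special fiber are zip varieties satisfying the equality.
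\end{example}

\begin{example}
Let $X$ be a zip variety with $r\ge1$. Let $X'\to X$ be a non-trivial cyclic cover of degree prime to $p$, branched along a smooth ample divisor which is transversal to all strata. Then $X'$ is again a zip variety, and \eqref{eq:arakelov} is strict for $X'$. Thus the equality does not follow from the other hypotheses.
\end{example}

\begin{example}
The assumption $r\ge1$ cannot be dropped from Theorem~\ref{thm:A}. Let $c=d=1$, $X=\BP^1$, $C=\mathcal O(1)$ and $H=\mathcal O(1)\oplus\mathcal O(-1)$. Embed $D=\mathcal O(-p)$ into $H$ by coprime forms of degrees $p+1$ and $p-1$, the second without multiple zeros. This gives a zip whose Hasse invariant has simple zeros, so $X$ is a zip variety. But $\deg(K_X-2\omega)=-4$.
\end{example}

\begin{thebibliography}{SGA1}

\bibitem[BCL]{BCL} U.~Bader, P.-E.~Caprace, J.~L\'ecureux, \emph{On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow}, J. Amer. Math. Soc. 32 (2019).

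\bibitem[Bo]{Bo} G.~Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard University, 2015.

\bibitem[EG]{EG} T.~Ekedahl, G.~van der Geer, \emph{Cycle classes of the E-O stratification on the moduli of abelian varieties}, in: Algebra, Arithmetic, and Geometry I, Progr. Math. 269 (2009).

\bibitem[FH]{FH} W.~Feit, G.~Higman, \emph{The nonexistence of certain generalized polygons}, J. Algebra 1 (1964).

\bibitem[GHN]{GHN} U.~G\"ortz, X.~He, S.~Nie, \emph{Basic loci of Coxeter type with arbitrary parahoric level}, preprint (2020); Canad. J. Math. 76 (2024).

\bibitem[GK1]{GK} W.~Goldring, J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).

\bibitem[GK2]{GK2} W.~Goldring, J.-S.~Koskivirta, \emph{Automorphic vector bundles with global sections on $G$-$\mathtt{Zip}^{\mathcal Z}$-schemes}, Compos. Math. 154 (2018).

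\bibitem[Ha]{Ha} S.~Harashita, \emph{Ekedahl--Oort strata contained in the supersingular locus and Deligne--Lusztig varieties}, J. Algebraic Geom. 19 (2010).

\bibitem[Ho]{Ho} M.~Hoeve, \emph{Ekedahl--Oort strata in the supersingular locus}, J. Lond. Math. Soc. 81 (2010).

\bibitem[Kl]{Kl} S.~Kleiman, \emph{The Picard scheme}, in: Fundamental Algebraic Geometry, Math. Surveys Monogr. 123 (2005).

\bibitem[Ma]{Ma} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mo]{Mo} S.~Mochizuki, \emph{A theory of ordinary $p$-adic curves}, Publ. RIMS 32 (1996).

\bibitem[MW]{MW} B.~Moonen, T.~Wedhorn, \emph{Discrete invariants of varieties in positive characteristic}, Int. Math. Res. Not. (2004).

\bibitem[MB]{MB} L.~Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\BP^1$}, Ast\'erisque 86 (1981).

\bibitem[Oo]{Oo} F.~Oort, \emph{A stratification of a moduli space of abelian varieties}, in: Moduli of Abelian Varieties, Progr. Math. 195 (2001).

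\bibitem[PWZ]{PWZ} R.~Pink, T.~Wedhorn, P.~Ziegler, \emph{$F$-zips with additional structure}, Pacific J. Math. 274 (2015).

\bibitem[RZ]{RZ} M.~Rapoport, Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141 (1996).

\bibitem[Ro]{Ro} M.~Ronan, \emph{Lectures on buildings}, Academic Press, 1989.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224 (1971).

\bibitem[St]{Stacks} The Stacks Project, chapter \emph{Fundamental Groups of Schemes}, section \emph{Lefschetz for the fundamental group}.

\bibitem[T1]{T1} J.~Tits, \emph{A local approach to buildings}, in: The Geometric Vein, Springer, 1981.

\bibitem[T2]{T2} J.~Tits, \emph{Immeubles de type affine}, in: Buildings and the Geometry of Diagrams, Lecture Notes in Math. 1181 (1986).

\bibitem[Ve]{Ve} T.~N.~Venkataramana, \emph{On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic}, Invent. Math. 92 (1988).

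\bibitem[VZ]{VZ} E.~Viehweg, K.~Zuo, \emph{Arakelov inequalities and the uniformization of certain rigid Shimura varieties}, J. Differential Geom. 77 (2007).

\bibitem[Wa]{Wa} Y.~Wakabayashi, \emph{Frobenius--Ehresmann structures and Cartan geometries in positive characteristic}, arXiv:2109.02826.

\bibitem[We]{We} R.~Weiss, \emph{The structure of affine buildings}, Ann. of Math. Stud. 168 (2009).

\bibitem[Ya]{Yau} S.-T.~Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. USA 74 (1977).

\bibitem[Zh]{Zh} C.~Zhang, \emph{Ekedahl--Oort strata for good reductions of Shimura varieties of Hodge type}, Canad. J. Math. 70 (2018).

\end{thebibliography}

\end{document}
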